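# Fully Dynamic All-Pairs Shortest Paths in Õ(n²) Worst-Case Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain the exact distance matrix of a real-weighted digraph under vertex updates in $\tilde O(n^2)$ worst-case time per update and $\tilde O(n^2)$ space. Both bounds are optimal up to logarithmic factors. The algorithm is Las Vegas and works against an adaptive adversary. The best previous worst-case bound was $\tilde O(n^{2.5})$, and its exponent had been conjectured to be optimal. For sparse graphs with integer weights, the same method maintains the exact minimum weight of a cycle in $\tilde O(m)$ worst-case time. It also gives exact distance oracles with worst-case update time $\tilde O(mn/q)$ and query time $\tilde O(q)$.

## 1. Introduction

Let $G$ be a weighted digraph on a fixed set $V$ of $n$ vertices. A *vertex update* replaces all edges incident to one vertex. We assume that $G$ never has a negative cycle.

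### Previous results

Demetrescu and Italiano [DI04] maintain all distances in $\tilde O(n^2)$ *amortized* time per update. This is optimal up to logarithmic factors, since one update can change $\Omega(n^2)$ distances. Whether the same bound holds in the worst case has remained open.

| Worst-case update time | Type | Reference |
|---|---|---|
| $\tilde O(n^{2+3/4})$ | deterministic | Thorup [Tho05] |
| $\tilde O(n^{2+2/3})$ | Monte Carlo | Abraham, Chechik, Krinninger [ACK17] |
| $\tilde O(n^{2+5/7})$; $\tilde O(n^{2+2/3})$ | deterministic; Las Vegas | Probst Gutenberg, Wulff-Nilsen [PW20] |
| $\tilde O(n^{2+41/61})$ | deterministic | Chechik, Zhang [CZ23] |
| $\tilde O(n^{2.5})$ | Monte Carlo | Mao [Mao24] |
| $\tilde O(n^2)$ | Las Vegas | **this paper** |

The exponent $2.5$ was identified as a barrier in [ACK17]. The conjecture that $O(n^{2.5-\varepsilon})$ is impossible is stated in [Mao24].

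For graphs with $m$ edges, Karczmarz [Kar21] maintains the minimum weight of a cycle exactly in $\tilde O(mn^{2/3})$ worst-case time, or $(1+\varepsilon)$-approximately in near-linear amortized time. He also maintains $k$ fixed distances in $\tilde O((m+k)n^{2/3})$ time. For arbitrary distance queries, Karczmarz and Sankowski [KS23] obtain update time $\tilde O(mn^{4/5})$ and query time $\tilde O(n^{4/5})$, deterministically. Amortized update time $\tilde O(m\sqrt n)$ is known with query time $O(n^{3/4})$ for unweighted distances [RZ11], and with query time $O(\sqrt n)$ for reachability [RZ08].

### New results

"With high probability" (w.h.p.) means with probability at least $1-n^{-c}$ over any polynomially long sequence of operations, for any chosen constant $c$. Both theorems hold against an adaptive adversary who sees all outputs.

**Theorem 1.** *For real edge weights, there is a randomized data structure that maintains the distance matrix, and a next-hop matrix of shortest paths, under vertex updates. Its output is always correct. W.h.p. preprocessing takes $\tilde O(n^3)$ time, every update takes $\tilde O(n^2)$ time, and the space is $\tilde O(n^2)$.*

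**Theorem 2.** *Suppose the weights are integers in $[-W,W]$ and there are never more than $m$ edges, where $m\ge n$. Let $\tilde O$ hide powers of $\log(nW)$. There are Monte Carlo data structures, correct w.h.p., with the following worst-case bounds under vertex updates.*

1. *For any $1\le q\le n$: exact distance queries in $\tilde O(q)$ time, with update time $\tilde O(mn/q)$.*
2. *The exact distances of $k$ fixed pairs, with update time $\tilde O(m+k)$.*
3. *The exact minimum weight of a cycle, with update time $\tilde O(m)$.*

*Preprocessing takes $\tilde O((m+k)n)$ time, with $k=0$ in parts 1 and 3.*

Part 3 achieves, exactly and in the worst case, the near-linear bound that [Kar21] obtained approximately and with amortization. That paper shows such a bound to be near-optimal under the $k$-Cycle hypothesis.

The weighted sparse results cited above allow real weights, whereas Theorem 2 needs integers. We do not give a deterministic algorithm, handle negative cycles, or optimize logarithmic factors.

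### The idea

Earlier algorithms store paths to and from a set of hubs and repair the paths that an update destroys. A vertex lying on too many stored paths is removed and made a hub of a smaller structure. A path with $h$ edges loads $h$ vertices, so the cost of this approach grows with the hop bound.

We use no hop bound. Each vertex has a *toll* that grows exponentially with its load, and we store only paths of small total toll. This keeps every load small. Vertices become hubs of the next structure with probability proportional to their tolls. Every future shortest path then either has small toll, so that the stored paths account for it, or contains one of the new hubs. Doubling the tolls on a small-toll path adds little to the total toll, however many edges the path has. Hence few hubs are created.

This requires a fast search for small-toll paths that loses nothing in length. The known algorithm with exact length takes $\tilde O(mn)$ time [GRKL01], and the faster ones [ABK25, Ash26] approximate the length. Section 3 gives two searches that are exact in length and exceed the toll budget by a logarithmic factor.

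We reuse several ideas: congestion control [Tho05], repair in a small auxiliary graph [ACK17], a hierarchy of hub sets [PW20], degree-weighted loads [Kar21], and estimating loads by sampling [Mao24]. Exponential tolls and their rounding come from online routing and covering [AAP93, AAABN03]. The scanning rule in Lemma 5 is inspired by [PVW20], and Section 6.1 by [Cha10].

## 2. Preliminaries

Paths are simple, while walks may repeat vertices. We write $w(P)$ for the length of $P$ and $P[u,v]$ for a subpath. For $y:V\to\mathbb R_{\ge0}$, the *toll* $y(P)$ is the sum of $y$ over the distinct vertices of $P$. Real weights are only added, subtracted and compared, so they may also be lexicographically ordered tuples. Let $G_T$ be the graph after $T$ updates.

**Adaptivity.** Every correct output will be a function of the current graph and query alone. Fix the adversary's coins and consider the operations it would issue on seeing correct outputs. The actual interaction follows this fixed sequence until the first failure. It therefore suffices to analyze a fixed sequence.

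**Negative weights.** We maintain $p(x)=\min_u \operatorname{dist}(u,x)$. The reduced weights $w(uv)+p(u)-p(v)$ are nonnegative, and they shift all walks with given endpoints equally. For integer weights, $|p|\le nW$.

After an update at $v$, the old $p$ still gives nonnegative reduced weights on $G-v$. Two runs of Dijkstra's algorithm therefore compute the corresponding function $p^-$ of $G-v$ and all distances $\operatorname{dist}(v,x)$. The new values are
$$p(v)=\min\{0,\ \min_u (p^-(u)+w(uv))\},\qquad p(x)=\min\{p^-(x),\ p(v)+\operatorname{dist}(v,x)\}.$$
All searches in subgraphs of $G_T$, or of its reverse, use the reduced weights of time $T$.

**Lemma 3.** *A process tosses coins whose heads probabilities may depend on the past. Let $X$ be the number of heads so far and $S$ the sum of the probabilities so far. With probability at least $1-2e^{-\lambda}$, at all times*
$$X\le 2S+\lambda\qquad\text{and}\qquad S\le 2X+2\lambda .$$

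*Proof.* An indicator $I$ with mean $p$ satisfies $\mathbb E e^{I}\le e^{2p}$ and $\mathbb E e^{-I}\le e^{-p/2}$. So $e^{X-2S}$ and $e^{S/2-X}$ are nonnegative supermartingales starting at $1$. By the maximal inequality, each ever exceeds $e^\lambda$ with probability at most $e^{-\lambda}$. ∎

## 3. Searching for small-toll paths

The input is an $N$-vertex digraph with nonnegative lengths, a root $r$, tolls $y$ with $y(r)=0$, and a budget $\beta$. A path from $r$ is *light* if its toll is at most $\beta$. A *search with slack $\kappa$* returns paths $Q(v)$ from $r$ to some of the vertices $v$, such that:

- every returned path has toll at most $\kappa\beta$;
- for every light path $P$ ending at $v$, the path $Q(v)$ exists and $w(Q(v))\le w(P)$.

The output is a tree whose nodes are paths, each extending its parent by one edge. In both proofs below we scale so that $\beta=1$ and delete all vertices of toll greater than $1$.

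**Lemma 4.** *For integer lengths in $[0,B]$, a search with slack $O(\log (NB))$ can be done with $O(\log(NB))$ runs of Dijkstra's algorithm.*

*Proof.* Maintain walks $Q(v)$ with lengths $\phi(v)$. Initially $\phi(r)=0$, and $\phi=\infty$ elsewhere.

In round $i=0,1,\dots$, put $\mu=2^{i-1}$ and run Dijkstra's algorithm as follows. Each vertex starts with key $\phi(v)$ and *fresh toll* $z(v)=0$. Relaxing $uv$ proposes the key
$$\operatorname{key}(u)+w(uv)+\mu y(v).$$
If this is strictly smaller than the key of $v$, adopt it and set $z(v)=z(u)+y(v)$ and $Q(v)=Q(u)\,v$. A vertex extracted with $z>3$ is *cut*, and its edges are not relaxed. At the end of the round, set $\phi(v)=w(Q(v))=\operatorname{key}(v)-\mu z(v)$.

Fresh tolls are at most $4$, so each round raises the maximum toll by at most $4$. A walk that replaces the previous round's $Q(v)$ is strictly shorter than all walks to $v$ from earlier rounds. It cannot have one of them as a prefix, so all the walks are simple.

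Fix a light path $P$ to $t$ and define its *gain*
$$g=\max_{v\in P}\big(w(P[r,v])-\phi(v)\big)\ge0.$$
We claim that after round $i$, either $\phi(t)\le w(P)$ or $g\ge2^i$. The first alternative persists once it holds, so suppose it fails before round $i$. Let $v$ attain the gain $g$ at that time.

If no vertex of $P[v,t]$ is cut, the new $\phi(t)$ is at most $w(P)-g+\mu$. For $i=0$, integrality gives $\phi(t)\le w(P)$. For $i>0$ the same follows because $g\ge\mu$ by induction.

Otherwise let $u$ be the first cut vertex on $P[v,t]$. Its key is at most $w(P[r,u])+\mu$ and $z(u)>3$. So its new length is less than $w(P[r,u])-2\mu$, and the new gain is at least $2\mu=2^i$.

This proves the claim. Since $g\le w(P)\le NB$, we can stop once $2^i>NB$. ∎

**Lemma 5.** *For real lengths, a search with slack $O(\log N)$ can be done in $\tilde O(N^2)$ time.*

*Proof.* Let $J=\lceil\log_2N\rceil$, $F=3N(J+1)$ and $a(v)=1+\lfloor Ny(v)\rfloor$. A light path $P$ has $a(P)\le2N$.

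**Algorithm.** Each vertex has an integer label $f(v)$ and possibly a current path. Initially $f(r)=0$ with the trivial path, and $f=F$ elsewhere.

A priority queue holds *offers*, each with a key, a target, a value and a path. Repeatedly extract an offer of least key and set the *clock*, initially $0$, to that key. If the value is less than the target's label, *accept* the offer: the target takes its value and its path. The output $Q(v)$ is the first path that $v$ holds.

To *fire* an edge $uv$ is to insert an offer to $v$ with key $\text{clock}+w(uv)$, value $f(u)+a(u)$, and the path of $u$ extended by $v$. If $u$ has no path, this offer has value above $F$ and is never accepted.

To decide when edges fire, sort the out-neighbours of each $u$ by edge length into a list $A_{J+1}(u)$. An out-neighbour $v$ *passes test $j$* if
$$\lfloor f(v)/2^j\rfloor\ge\lfloor f(u)/2^j\rfloor.$$
For $j=J,\dots,1$, let $A_j(u)$ consist of the first $2^j$ members of $A_{j+1}(u)$ that pass test $j$, or all of them if there are fewer. The lists are updated after each acceptance. A *$j$-epoch* of $u$ is a maximal period in which $\lfloor f(u)/2^j\rfloor$ is constant. The firing rule is:

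> For each $0\le j\le J$ and each $j$-epoch of $u$, fire $uv$ at the first moment of the epoch at which $v\in A_{j+1}(u)$.

The clock never decreases, and an offered path is no longer than its key. Values increase along a path, while accepted values at a vertex decrease. Hence accepted paths are simple. Their tolls are at most $F/N+1=O(\log N)$.

**Running time.** Passing test $j$ implies passing all higher tests. By downward induction on $j$, a vertex $v$ is in $A_j(u)$ exactly when it passes test $j$ and, for every $j\le h\le J$, fewer than $2^h$ earlier out-neighbours pass test $h$. During a $j$-epoch, the sets passing these tests only shrink. So within the epoch a member leaves $A_j(u)$ only by failing test $j$, it never returns, and newcomers join at the end.

Let $I_j$ count the firings at $u$ for index $j$. There are at most $F/2^j+1$ $j$-epochs, so $I_J=O(F)$. For $j<J$, at most $2^{j+1}$ firings occur at the start of each epoch, which is $O(F)$ in total. Every other firing is caused by a vertex joining $A_{j+1}(u)$. This happens at most once per vertex and $(j+1)$-epoch, and that vertex then belongs to $A_{j+2}(u)$. Thus $I_j\le I_{j+1}+O(F)$, and there are $O(NFJ^2)$ firings overall.

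Maintain $A_j(u)$ with a pointer that moves forward through $A_{j+1}(u)$ and restarts in each $j$-epoch. When $v$ joins, put the threshold $2^j\lfloor f(u)/2^j\rfloor$ in a heap at $v$. This signals when $v$ must leave; thresholds from finished epochs are ignored. Refill affected lists in decreasing order of $j$. Pointer moves and heap entries number $O(I_j)$, so the total time is $\tilde O(N^2)$.

**Correctness.** Let $P=v_0\dots v_\ell$ be light, and put $\theta_i=w(P[v_0,v_i])$. Let *moment $i$* be the first time between extractions at which no queued key is at most $\theta_i$. Let $f_i$ denote the labels at that moment, and set
$$e_i=f_i(v_i)-\sum_{h<i}a(v_h),\qquad\text{so that } e_0=0.$$

Suppose $e_{i+1}>e_i$, and write $u=v_i$ and $v=v_{i+1}$. Consider the lists at moment $i$. If $x\in A_{j+1}(u)$ and $w(ux)\le w(uv)$, then $ux$ has been fired in the current $j$-epoch with key at most $\theta_{i+1}$. Therefore
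$$f_{i+1}(x)\le f_i(u)+2^j-1+a(u).\tag{1}$$
The case $j=0$ shows that $v\notin A_1(u)$. So $v\in A_{j+1}(u)\setminus A_j(u)$ for some $1\le j\le J$. Call $j$ the *type* of step $i$. By (1),
$$e_{i+1}<e_i+2^j.\tag{2}$$
The vertex $v$ passes test $j$, since otherwise $f_i(v)<f_i(u)$ and $e_{i+1}<e_i$. So $A_j(u)$ has $2^j$ members, all preceding $v$. Call them the *witnesses* of step $i$. Each witness $x$ satisfies (1) and
$$f_i(x)>f_i(u)-2^j.\tag{3}$$

Let $E_i=\max_{h\le i}e_h$. Whenever $E_{i+1}>E_i$, divide the increase equally among the witnesses of step $i$. Fix $x$ and $j$, and let $i\le i'$ be the first and last steps of type $j$ that charge $x$. If $i<i'$, then (3) and (1) give
$$f_{i'}(v_{i'})-2^j<f_{i'}(x)\le f_{i+1}(x)<f_i(v_i)+2^j+a(v_i).$$
Hence $e_{i'}<e_i+2^{j+1}$, which also holds if $i=i'$. By (2),
$$E_{i'+1}=e_{i'+1}<E_i+3\cdot2^j.$$
So $x$ is charged at most $3$ for each type, and $E_\ell\le3NJ$.

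It follows that $f_\ell(v_\ell)\le3NJ+2N<F$. Thus $v_\ell$ received its first path when the clock was at most $w(P)$, and $w(Q(v_\ell))\le w(P)$. ∎

## 4. Layers

### 4.1 Definitions

Fix $L\ge0$ with $2^L\le n$. A *layer* has a level $j\in\{0,\dots,L\}$ and a time $T_j$. If $j<L$, it has a parent of level $j+1$ with $0\le T_j-T_{j+1}\le3\cdot2^j$. When discussing a layer, we index it and its ancestors by their levels.

Building a layer produces tolls $y_j$ and a set $R_j$ of *marked* vertices. Let $D_j$ be the set of vertices updated in $(T_{j+1},T_j]$, with $D_L=\emptyset$. The *hubs* are
$$H_L=V,\qquad H_j=D_j\cup R_{j+1}\quad(j<L).$$

Each hub $c\in H_i$ creates two *sources* of level $i$: a forward source whose graph is $G_{T_i}$, and a backward source whose graph is the reverse of $G_{T_i}$. A layer inherits all sources of its ancestors. For a source $\sigma$ of level $i$ and $j\le i$, let $G_j^\sigma$ be its graph with the vertices of $D_j\cup\dots\cup D_{i-1}$ deleted. Up to reversal, this is a subgraph of $G_{T_j}$.

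A source $\sigma$ has a *slot* $(\sigma,v)$ for each $v\in V$. A slot holds a walk, or is empty and has length $\infty$. We maintain the following for every source $\sigma$, with hub $c$ and level $i$.

> **Invariant.** In a layer of level $j$, a nonempty slot $(\sigma,v)$ holds a $c\to v$ walk in $G_j^\sigma$. The slot's length is at most $w(P)$ for every $c\to v$ path $P$ in $G_j^\sigma$ that has $y_h(P)\le\beta$ for all $j\le h\le i$.

Each slot has a fixed *cost*, depending on the setting.

- **Real setting.** The cost is $n$. Put $M=n^2$ and use Lemma 5.
- **Integer setting.** The cost of $(\sigma,v)$ is $1$, plus the in-degree of $v$ in the graph of $\sigma$, plus the number of fixed pairs containing $v$. Put $M=n+m+2k$ and use Lemma 4.

The slots of one source cost at most $M$ in total.

Stored walks will have at most $(L+1)n$ vertices, so the slack $\kappa$ is $O(\log n)$ in the real setting and $O(\log(nW))$ in the integer setting. Set
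$$\beta=2\lambda+3,\qquad K=(\kappa+1)\beta,\qquad \tau=\frac{32KMn}{2^L}.$$
Here the integer $\lambda$ is a sufficiently large constant multiple of $\log(n\kappa)$. In particular, $\lambda\ge1+\log_2(nK)$.

### 4.2 Building a layer

Start with $y\equiv1/n$, $R=\emptyset$, and the slot contents of the parent. A slot is *broken* if its source is new or its inherited walk meets $D_j$. It is *suspect* if its inherited walk meets the current set $R$.

Process the sources that have a broken slot, one at a time. For such a source $\sigma$ with hub $c$, do the following.

1. Let $U$ be the set of vertices $v$ of $G_j^\sigma$ whose slot $(\sigma,v)$ is broken or suspect.

2. Add a root $r$ to $G_j^\sigma[U]$. For $v\in U\setminus\{c\}$, consider the walks formed by the contents of a slot $(\sigma,u)$ with $u\notin U$, followed by an edge $uv$ of $G_j^\sigma$. If there are any, add an edge $rv$ representing a shortest one. If $c\in U$, add an edge $rc$ representing the trivial walk.

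3. Search this graph with the current tolls and budget $\beta$. In each **broken** slot $(\sigma,v)$, store the walk represented by $Q(v)$, or make the slot empty if there is none. Each newly stored walk is a *record*, and its cost is that of its slot.

4. Sample at most one of these new records, choosing each with probability $\text{cost}/\tau$. These probabilities sum to at most $M/\tau\le1$. For each distinct vertex $x$ of the sampled record, add $x$ to $R$ with probability $\min\{1,y(x)\}$, and then double $y(x)$.

Finally set $y_j=y$ and $R_j=R$.

A slot that is suspect but not broken takes part in the search but keeps its contents. This is what prevents marks from generating further marks.

**Lemma 6.** *The invariant holds for every outcome of the coins.*

*Proof.* Unbroken slots inherit it from the parent, and new records are walks in $G_j^\sigma$. Let $(\sigma,v)$ be broken and let $P$ be as in the invariant. Tolls only grow, so $y(P)\le y_j(P)\le\beta$ during the search.

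If $P\subseteq U$, then $r$ followed by $P$ is a light path of length $w(P)$. Otherwise let $u$ be the last vertex of $P$ outside $U$. Its slot is unbroken, so it has length at most $w(P[c,u])$. Then $r$ followed by the part of $P$ after $u$ is a light path of length at most $w(P)$. In both cases $w(Q(v))\le w(P)$. ∎

### 4.3 Analysis

**Lemma 7.** *Let $P\subseteq V$ be fixed before the layer is built. With probability at least $1-2e^{-\lambda}$, at all times either $P\cap R\ne\emptyset$ or $y(P)\le\beta-2$.*

*Proof.* Apply Lemma 3 to the marking coins of the vertices of $P$. While none has come up heads, each had probability less than $1$, equal to the corresponding toll increase. These probabilities sum to at most $2\lambda$. Initially $y(P)\le1$. ∎

The *load* of a vertex is the total cost of all records containing it, in the layer and its ancestors. Superseded records count too. Let $C_j$ be the total cost of the broken slots, and put
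$$\Gamma=4(L+1)\lambda\tau,\qquad \Lambda=K(L+1)\lambda.$$

**Lemma 8.** *W.h.p. all loads are at most $\Gamma$, $\ |R_j|\le104\Lambda2^j$, and $C_j=\tilde O(2^j\tau)$.*

*Proof.* Condition on the ancestors and apply Lemma 7 to each of their polynomially many records. The inherited walks used in step 2 are not suspect, so their current tolls are at most $\beta$. Hence every new record has toll at most $\beta+\kappa\beta=K$ when it is created.

*Loads.* Fix a vertex $x$. Regard each execution of step 4 as a coin that is heads when the sampled record contains $x$. The heads probabilities sum to $1/\tau$ times the load that this layer adds to $x$. Each head doubles $y(x)$, which starts at $1/n$ and is at most $K$ just before any doubling. So there are at most $1+\log_2(nK)\le\lambda$ heads. By Lemma 3, the layer adds load at most $4\lambda\tau$. Summing over the levels gives $\Gamma$.

*Marks.* The load bound for the parent gives
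$$C_j\le|D_j|\Gamma+2M|H_j|.\tag{4}$$
By Lemma 3, at most $2C_j/\tau+\lambda$ records are sampled. The marking probabilities on each sum to at most $K$. Lemma 3, (4) and $|D_j|\le3\cdot2^j$ now give
$$|R_j|\le\frac{4KC_j}{\tau}+3K\lambda\le51\Lambda2^j+\frac{2^L}{4n}|H_j|.$$
For $j=L$ the last term is $2^L/4$. For $j<L$, by induction it is at most
$$\frac{3\cdot2^j+104\Lambda2^{j+1}}4\le53\Lambda2^j.$$
This proves the bound on $|R_j|$. In both cases $M|H_j|=\tilde O(2^j\tau)$, so (4) gives the bound on $C_j$. ∎

**Lemma 9.** *W.h.p. a layer of level $j$ is built in $\tilde O(2^j\tau)$ time, without modifying its ancestors. In the real setting with $2^L>n/2$, it uses $\tilde O(n^2)$ space.*

*Proof.* A layer keeps a dictionary of the slots it rewrites, so a lookup consults at most $L+1$ dictionaries. A record is stored as its length, a node of its search tree, and a pointer to the inherited record it extends, if any. It consists of at most $L+1$ simple pieces.

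We need to list the records containing a given vertex. After each search, prune the tree to the nodes that lead to records, and list those records in preorder. The records in the subtree of a node form a nonempty interval. File the interval of each non-root node under that node's last vertex. Also file the interval of each child of the root under the inherited record it extends.

To list the records containing $x$, read the intervals filed under $x$. Then, for each record found, read once the intervals filed under that record. Tree paths are simple, so each record is met at most twice. Every record costs at least $1$, so the listing takes $\tilde O(\Gamma)$ time. We do this in the ancestors for each $x\in D_j$, and for each $x$ when it is first marked, and discard superseded records. This identifies all inherited slots that are broken or suspect.

Steps 1–3 take time near-linear in the cost of the source's broken and suspect slots. For Lemma 5 this uses $|U|^2\le n|U|$. Over all sources, that cost is at most
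$$C_j+|R_j|\Gamma=\tilde O(2^j\tau).$$
Step 4 reads $\tilde O(2^j)$ sampled records in $\tilde O(n)$ time each.

For the space bound, note that $\Gamma=\tilde O(n^2)$ in this case. Pruned tree nodes ending at the same vertex have disjoint intervals, and each record costs $n$. So at most $\Gamma/n$ nodes end at any vertex, and there are at most $\Gamma$ nodes in total. There are $\tilde O(n^2)$ slots, and one search needs $\tilde O(n^2)$ working space. ∎

## 5. The dynamic algorithm

### 5.1 Schedule

We build a layer of level $j$ for every time $T$ divisible by $2^j$. The layers of time $0$ are built top-down during preprocessing, in $\tilde O(2^L\tau)=\tilde O(Mn)$ time.

For $T>0$, we save a copy of $G_T$ and spread the work over updates $T,\dots,T+2^j-1$. If $j<L$, the parent is the layer of level $j+1$ with time
$$\max\{0,\ 2^{j+1}(\lfloor T/2^{j+1}\rfloor-1)\}.$$
This layer is complete before update $T$, and its time is at least $T-3\cdot2^j$.

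By Lemma 9, it suffices w.h.p. to spend $\tilde O(\tau)$ time per level per update. A layer of level $j$ and time $T$ is not needed after time $T+4\cdot2^j$. So only $O(1)$ layers per level exist at once.

During update $T$ we complete a layer of level $0$ with $T_0=T$. We then run Dijkstra's algorithm in $G_T$ to and from each of the $\tilde O(1)$ vertices of $R_0$. The total update time is $\tilde O(\tau)$.

### 5.2 Recovering distances

A pair $(s,t)$ has two kinds of *candidates*.

- For each $c\in R_0$, the value $\operatorname{dist}(s,c)+\operatorname{dist}(c,t)$.
- For each level $i$ and hub $c\in H_i$, the length of its backward slot at $s$ plus the length of its forward slot at $t$.

Slots are read in the current level-$0$ layer, with the original weights. Every finite candidate is the length of an $s\to t$ walk in $G_T$.

Call a path $P$ of $G_T$ *covered* if, for every level $i$, either $P$ meets $R_i$ or $y_i(P)\le\beta$. By Lemma 7, any path fixed in advance is covered w.h.p.

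**Lemma 10.** *If $P$ is a covered $s\to t$ path, then some candidate for $(s,t)$ is at most $w(P)$. More precisely, suppose $P$ avoids $R_0$, and let $i$ be the least level such that $P$ meets $H_i$. Then for every $c\in P\cap H_i$, the two slots of its level-$i$ candidate have lengths at most $w(P[s,c])$ and $w(P[c,t])$.*

*Proof.* If $P$ meets $R_0$, the claim is immediate. Otherwise $i$ exists because $H_L=V$. The path $P$ avoids $R_0,H_0,\dots,H_{i-1}$, so it avoids $D_0,\dots,D_{i-1}$ and $R_0,\dots,R_i$. Thus $P$ is unchanged since time $T_i$, and $y_h(P)\le\beta$ for all $h\le i$. Apply the invariant to $P[c,t]$ and to the reverse of $P[s,c]$. ∎

Fix one shortest path for each time and each reachable pair. A union bound shows that, w.h.p., every distance always equals its least candidate.

### 5.3 Proof of Theorem 2

Use the integer setting. We cut off any update or query that exceeds its time bound and count this as a failure.

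**Part 1.** Choose $L$ with $2^L\le q<2^{L+1}$, so that $\tau=\tilde O(mn/q)$. A query $(s,t)$ examines the candidates from $R_0$, from all hubs of levels below $L$, and from the single hub $s\in H_L$. This suffices, since for $i=L$ we may take $c=s$ in Lemma 10. By Lemma 8 there are $\tilde O(q)$ such candidates.

**Part 2.** Take $L=\lfloor\log_2n\rfloor$, so that $\tau=\tilde O(m+k)$. For each fixed pair, a layer keeps the slot-based candidates in a persistent balanced search tree derived from its parent's tree. Rewriting a slot changes at most as many candidates as the slot's cost. The extra time per layer is therefore $\tilde O(k+C_j)$. After an update, compare each tree's minimum with the candidates from $R_0$.

**Part 3.** Take the same $L$. Consider each forward source $\sigma$, with hub $c$ and level $i$, and each edge $uc$ of $G_{T_i}$. Keep the length of slot $(\sigma,u)$ plus the weight of this edge in one global persistent search tree. Rewriting a slot changes at most one value.

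If the slot is nonempty, neither $c$ nor $u$ has been updated since $T_i$. So each finite value is the length of a nontrivial closed walk in $G_T$, and is at least the minimum cycle weight.

Fix a minimum-weight cycle. If it meets $R_0$, its weight is found from the Dijkstra runs by trying all edges entering $R_0$. Otherwise let $i$ be the least level whose hubs it meets, let $c$ be such a hub, and let $u$ precede $c$ on the cycle. By Lemma 7 applied to the cycle's vertex set, the path from $c$ to $u$ along the cycle is covered w.h.p. By Lemma 10, the search tree contains the cycle's weight. ∎

## 6. Proof of Theorem 1

Use the real setting with $L=\lfloor\log_2n\rfloor$, so that $\tau=\tilde O(n^2)$. Each slot belongs to $n$ candidates. Keeping a search tree for every pair, as in part 2 above, already gives $\tilde O(n^2)$ worst-case update time with answers correct w.h.p. It remains to reduce the space, produce next hops, and eliminate errors.

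### 6.1 Quadratic space

We replace the search trees with a structure that finds the least slot-based candidate of every pair. Let $X_j$ be the set of broken slots of a layer. Then $|X_j|=C_j/n=\tilde O(2^jn)$. The layer will also choose a set $Y_j$ of *deferred* slots. Put $Z_j=X_j\cup Y_{j+1}$, with $Y_{L+1}=\emptyset$.

The *cell* $(s,t,i)$ consists of the candidates for $(s,t)$ that use a slot of $Z_i$. It has size at most $(L+1)n$. After grouping $Z_i$ by direction and vertex, we can scan a cell in $\tilde O(1+\text{size})$ time.

A layer of level $j$ stores a *leader* for each cell of level $i\ge j$. A leader is a candidate of the cell, or is absent and has value $\infty$. We maintain:

> $(*)$ The leader's value is at most that of every candidate of the cell that uses no slot of $Y_j\cup Z_j\cup\dots\cup Z_{i-1}$.

Once the slots of the layer are built, copy the parent's leaders. Set $Y_j=\emptyset$, and give every slot a counter equal to $0$. Then process each new cell, and each cell whose leader uses a slot of $X_j$, as follows.

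1. Choose as leader the least candidate of the cell that uses no slot of the current $Y_j$, if there is one.
2. Add the size of the cell to the counters of the leader's two slots.
3. Put a slot into $Y_j$ when its counter reaches $\eta=8(L+1)n$.

Processed cells satisfy $(*)$ because $Y_j$ only grows. The other cells inherit $(*)$, because $Y_{j+1}\subseteq Z_j$ and the values being compared have not changed.

Counters stay below $2\eta$. So the inherited leaders that use a given slot belong to cells of total size at most $2(L+1)\eta$. The total size of the processed cells is therefore
$$S\le n|Z_j|+2(L+1)\eta|X_j|.$$
Consequently
$$|Y_j|\le\frac{2S}{\eta}\le\frac{|Y_{j+1}|}4+5(L+1)|X_j|.$$
This recurrence gives $|Y_j|=\tilde O(2^jn)$. The extra time per layer is thus $\tilde O(2^jn^2)$, and the extra space is $\tilde O(n^2)$.

After an update, examine all leaders, all candidates using a slot of $Y_0$, and all candidates from $R_0$. This takes $\tilde O(n^2)$ time. Any other candidate uses a slot of some $Z_i$, since every slot is broken when it is created. For the least such $i$, property $(*)$ with $j=0$ provides a leader that is at least as good. So we obtain the least candidate of every pair.

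### 6.2 Next hops

Number the vertices and run the algorithm on the following graph with lexicographic weights. Each edge $uv$ gets weight $(w(uv),1,0)$. Each vertex $s$ gets a copy $s'$, with an edge $s'v$ of weight $(w(sv),1,v)$ for every edge $sv$. One update of $G$ becomes two vertex updates.

For $s\ne t$ with $t$ reachable from $s$, the distance from $s'$ to $t$ is
$$(\operatorname{dist}(s,t),\ h(s,t),\ \operatorname{next}(s,t)).$$
Here $h(s,t)$ is the least number of edges on a shortest path, and $\operatorname{next}(s,t)$ is the least second vertex among shortest paths with that many edges. Following $\operatorname{next}$ traces a shortest path. These outputs depend only on the graph, as Section 2 requires.

### 6.3 Certifying the output

For $s\neq t$, write the computed value for $(s',t)$ as $(\delta(s,t),\nu(s,t))$, where $\delta$ consists of the first two coordinates. Put $\delta(t,t)=(0,0)$. We run two tests.

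1. For each finite value with $s\ne t$, check that $\delta(s,t)=(w(s\nu),1)+\delta(\nu,t)$, where $\nu=\nu(s,t)$. If this holds, the pointers $\nu(\cdot,t)$ form a tree directed towards $t$. Call its paths $P(s,t)$.
2. For each such path and each level $i$, check that it meets $R_i$ or has $y_i$-toll at most $\beta-2$.

Both tests take $\tilde O(n^2)$ time, by traversing the trees. W.h.p. the output is correct. In that case the paths $P(s,t)$ are the ones determined by the graph, so by Lemma 7 both tests pass w.h.p.

Conversely, suppose both tests pass. We show that the output is correct, whatever the coins were. Unreachable pairs have no finite candidate. For reachable pairs we use induction on $h(s,t)$.

Let $v=\operatorname{next}(s,t)$ be the true next hop. By induction $\delta(v,t)$ is correct, so $s'$ followed by $P(v,t)$ is a lexicographically shortest path from $s'$ to $t$. An unmarked vertex has toll less than $2$, because doubling a toll of at least $1$ always marks the vertex. Test 2 therefore implies that this path is covered. Lemma 6, Lemma 10 and property $(*)$ hold for all outcomes of the coins, so the value for $(s',t)$ is correct.

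If a test fails, or a time or space bound is exceeded, we compute the answer from scratch and restart the data structure. W.h.p. this never happens. This completes the proof of Theorem 1. ∎
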